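# The space of orthonormal wavelets is homeomorphic to Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the wavelet connectivity problem of Larson and Weiss. The set of all orthonormal wavelets, with the $L^2$ norm, is path-connected, and is in fact homeomorphic to $\ell^2$. The same is true of the set of Parseval wavelets. We also answer two questions of Larson by showing that the Riesz wavelets form a dense, path-connected subset of $L^2$. The results hold in every dimension, for every expansive integer dilation and every number of generators.

## 1. Introduction

Let $A$ be a $d\times d$ integer matrix whose eigenvalues all have modulus greater than $1$. Put $N=|\det A|$ and fix an integer $L\ge1$. On the complex space $L^2(\mathbb R^d)$ let $Du=N^{1/2}u(A\,\cdot)$ and $T_ku=u(\cdot-k)$. A tuple $\Psi=(\psi_1,\dots,\psi_L)\in L^2(\mathbb R^d;\mathbb C^L)$ generates the system
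$$\{D^jT_k\psi_l:\ j\in\mathbb Z,\ k\in\mathbb Z^d,\ 1\le l\le L\}.$$
Let $\mathcal W$, $\mathcal P$ and $\mathcal R$ be the sets of those $\Psi$ for which this system is an orthonormal basis, a Parseval frame and a Riesz basis, respectively. All three carry the $L^2$ norm topology. The classical case is $d=L=1$, $A=2$.

### Previous results

Around 1995 Larson and Weiss independently asked whether $\mathcal W$ is path-connected (see [DL]). The survey of Bownik and Rzeszotnik [BR2, Problem 2.1] calls this the most prominent problem about the set of all wavelets. It records the problem as open even in the classical case, as are its variants for $\mathcal P$ and $\mathcal R$. Path-connectedness was known for:

- wavelets that come from a multiresolution analysis (the Wutam Consortium [W]);
- minimally supported frequency wavelets (Speegle [S]);
- several proper subclasses of $\mathcal P$ (Paluszyński–Šikić–Weiss–Xiao [PSWX], Garrigós–Hernández–Šikić–Soria [GHSS]);
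- the larger set of all frame wavelets, which is also dense in $L^2$ (Bownik [B3]).

Larson also asked whether $\mathcal R$ is dense [BR2, Problem 2.4]. Cabrelli and Molter [CM] proved density when the dilation and the lattice may vary with the accuracy of approximation.

### New results

**Theorem A.** *The spaces $\mathcal W$ and $\mathcal P$ are both homeomorphic to $\ell^2$. In particular they are path-connected, locally path-connected and contractible.*

**Theorem B.** *The set $\mathcal R$ is path-connected and dense in $L^2(\mathbb R^d;\mathbb C^L)$.*

Theorem A rests on a structure theorem for Parseval wavelets. Let
$$V(\Psi)=\overline{\operatorname{span}}\{D^jT_k\psi_l:\ j<0,\ k\in\mathbb Z^d,\ 1\le l\le L\}$$
be the space of negative dilates. For $\Psi\in\mathcal P$ it is invariant under integer translations, so it has a dimension (multiplicity) function $m_\Psi$ on $\mathbb R^d/\mathbb Z^d$.

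**Theorem C.** *Let $\Psi\in\mathcal P$.*

1. *We have $\int m_\Psi\le L/(N-1)$. Consequently $\bigcap_jD^jV(\Psi)=\{0\}$.*
2. *There is $\Psi'\in\mathcal W$ with $\|\Psi-\Psi'\|^2\le\frac{N+1}{N-1}\,(L-\|\Psi\|^2)$.*

Whether the intersection in part 1 is trivial is Baggett's problem [BR2, Problem 2.5]. Bownik and Rzeszotnik [BR1] proved that it is trivial if $m_\Psi\not\equiv\infty$. An affirmative answer in the classical case was announced in a preprint of Dai [D], which we do not use. What we need is the sharp bound on $\int m_\Psi$.

### Method

Dutkay and Jorgensen [DJ] build multiresolutions from a filter over a finite-to-one endomorphism $r$ and study them through the ergodic theory of $r$. Theorem C shows that, conversely, every Parseval wavelet comes from a matrix filter of integrable size over the toral endomorphism $r$ induced by $A^T$. We cut and paste such filters along almost $r$-invariant sets. This gives a substitute for convex combinations, from which we construct a retraction of a Hilbert space onto $\mathcal W$.

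Our fiberization is that of Ron and Shen [RS], and our filter banks are a form of the generalized filters of [BJMP]. The use of almost invariant sets is analogous to the use of central sequences by Popa and Takesaki [PT]. The iteration in Section 6 is in the spirit of Michael [M]. The proof of Theorem B is separate and uses hyperfiniteness.

## 2. The wavelet equations as an operator identity

Put $B=A^T$ and $\mathbb T=\mathbb R^d/\mathbb Z^d$. Lebesgue measure and Haar probability measure are both written $|\cdot|$. We regard a point $x\in\mathbb T$ also as a coset, that is, as a countable subset of $\mathbb R^d$. The coset of $\xi$ is $[\xi]$.

The map $r[\xi]=[B\xi]$ is $N$-to-one, measure preserving and ergodic. The torus splits into $N$ measurable *branches*, each of which $r$ maps bijectively onto $\mathbb T$. The transfer operator
$$Ru(x)=\sum_{ry=x}u(y)\qquad\text{satisfies}\qquad\int Ru=N\int u .$$

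Pointwise statements are meant almost everywhere. We enlarge exceptional sets so that they contain $0$ and are invariant under $B^{\pm1}$ and integer translations. Bases, isometries and polar decompositions in finite-dimensional fibers are chosen measurably, by applying the Gram–Schmidt process in a fixed measurable order.

Choose a norm on $\mathbb R^d$ in which $B^{-1}$ is a strict contraction. Let $\Omega$ be an open ball about $0$ in this norm, so small that $B\Omega$ maps injectively into $\mathbb T$. Put $\Omega_p=B^{-p}\Omega$ and $\Delta=\Omega\setminus\Omega_1$. The sets $B^j\Delta$, $j\in\mathbb Z$, partition $\mathbb R^d\setminus\{0\}$.

We identify $\Psi$ with its Fourier transform $f(\xi)=\int\Psi(t)e^{-2\pi it\cdot\xi}dt$. We use the standard characterization [B1, CCMW]: a function $f\in L^2(\mathbb R^d;\mathbb C^L)$ belongs to $\mathcal P$ if and only if
$$\sum_{j\in\mathbb Z}|f(B^j\xi)|^2=1,\tag{1}$$
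$$\sum_{j\ge0}\langle f(B^j\xi),f(B^j(\xi+q))\rangle=0\qquad(q\in\mathbb Z^d\setminus B\mathbb Z^d).\tag{2}$$
For example, $(1_\Delta,0,\dots,0)\in\mathcal P$. The vectors of a Parseval frame have norm at most $1$, and they form an orthonormal basis exactly when all have norm $1$. Hence
$$\mathcal W=\{f\in\mathcal P:\|f\|^2=L\}.$$

A *kernel* is a measurable function $P(\xi,\eta)$, defined for $\xi-\eta\in\mathbb Z^d$, whose restriction $P(x)$ to each coset $x$ is a positive semidefinite matrix. Kernels are ordered as quadratic forms on finitely supported vectors. Define
$$\tau(P)=\int_{\mathbb R^d}P(\xi,\xi)\,d\xi=\int_{\mathbb T}\operatorname{tr}P(x)\,dx,$$
$$\alpha P(\xi,\eta)=\begin{cases}P(B^{-1}\xi,B^{-1}\eta)&\text{if }\xi-\eta\in B\mathbb Z^d,\\0&\text{otherwise.}\end{cases}$$
The coset $x$ is the disjoint union of the sets $By$ with $ry=x$. Accordingly,
$$\alpha P(x)\cong\bigoplus_{ry=x}P(y).$$
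So $\alpha$ preserves order, and $\tau(\alpha P)=N\tau(P)$.

For a function $f:\mathbb R^d\to\mathbb C^L$, let $F(x)$ be the matrix with rows $f(\xi)$, $\xi\in x$. Then $FF^*$ is the kernel $\langle f(\xi),f(\eta)\rangle$.

**Lemma 1.** *Suppose that a kernel $P$ and a measurable function $f$ satisfy*
$$\alpha P=P+FF^*,\qquad\lim_{n\to\infty}P(B^{-n}\xi,B^{-n}\xi)=1.\tag{3}$$
*Then $0\le P\le\alpha P\le I$. If also $\tau(P)<\infty$, then $f\in\mathcal P$ and $\|f\|^2=(N-1)\tau(P)$.*

*Conversely, if $f\in\mathcal P$, then the kernel*
$$P_f(\xi,\eta)=\sum_{j\ge1}\langle f(B^j\xi),f(B^j\eta)\rangle$$
*satisfies (3), and $\tau(P_f)<\infty$.*

*Proof.* Assume (3). The kernels $\alpha^nP$ increase. They converge entrywise to $I$, because $\bigcap_nB^n\mathbb Z^d=\{0\}$. This proves the inequalities.

Suppose $\tau(P)<\infty$. Applying $\tau$ to (3) gives the formula for $\|f\|^2$. Evaluating (3) at $(B\xi,B\eta)$ and iterating gives
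$$P(\xi,\eta)=\sum_{j=1}^n\langle f(B^j\xi),f(B^j\eta)\rangle+P(B^n\xi,B^n\eta).$$
Since $\sum_n\int P(B^n\xi,B^n\xi)\,d\xi<\infty$, the last term tends to $0$ on the diagonal. By positivity it also tends to $0$ off the diagonal. Thus $P=P_f$.

Finally, let $f\in L^2$ be arbitrary. Then $\tau(P_f)=\|f\|^2/(N-1)$. The identity $\alpha P_f=P_f+FF^*$ holds automatically at the entries with $\xi-\eta\in B\mathbb Z^d$, and at the other entries it is exactly (2). The limit condition for $P_f$ is exactly (1). This proves both remaining assertions. ∎

In particular $FF^*\le I$ for $f\in\mathcal P$, and therefore
$$\sum_{\xi\in x}|f(\xi)|^2\le L\quad(f\in\mathcal P),\qquad\text{with equality if }f\in\mathcal W.\tag{4}$$

## 3. Proof of Theorem C, part 1

Let $f\in\mathcal P$ and $P=P_f$. Each $P(x)$ is a positive trace class operator on $\ell^2(x)$. For $t>0$ let $n_t(x)$ be the number of its eigenvalues greater than $t$, counted with multiplicity. Since $n_t\le t^{-1}\operatorname{tr}P$, the function $n_t$ is integrable.

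The operator $\alpha P(x)$ has $Rn_t(x)$ eigenvalues greater than $t$. It differs from $P(x)$ by an operator of rank at most $L$. The min-max principle gives
$$Rn_t\le n_t+L.$$
Integrating, we get $(N-1)\int n_t\le L$. Letting $t\downarrow0$, we conclude that
$$\int_{\mathbb T}\operatorname{rank}P(x)\,dx\le\frac L{N-1}.\tag{5}$$

Next we identify this rank with $m_\Psi$. The space $V=V(\Psi)$ is the closure of the range of the frame operator of the scales $j<0$. That operator is the identity minus the frame operator of the scales $j\ge0$, so it commutes with integer translations. Hence $V$ is shift-invariant.

For $j\ge1$, the restriction to $x$ of the Fourier transform of $D^{-j}T_k\psi_l$ is a nonzero multiple of $(f_l(B^j\xi))_{\xi\in x}$. These vectors span $\operatorname{ran}P(x)$. The range function description of shift-invariant spaces [B2] gives
$$V=\{u:\ \hat u|_x\in\operatorname{ran}P(x)\text{ for a.e. }x\}.$$
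So $m_\Psi=\operatorname{rank}P$, and (5) is the required bound. It is attained on $\mathcal W$, where $\int m_\Psi\ge\tau(P)=L/(N-1)$.

Let $Q(x)$ be the projection onto $\operatorname{ran}P(x)$, so that $\tau(Q)<\infty$. Let $\hat u$ be bounded and supported in a compact set $E$ with $0\notin E$. The fibers $\widehat{D^ju}|_x$, $j\ge0$, have squared norm at most $C=\sup_y\|\hat u|_y\|^2<\infty$ and are supported in $B^jE$. By the Cauchy–Schwarz inequality,
$$\|\operatorname{proj}_{D^{-j}V}u\|^2=\|\operatorname{proj}_VD^ju\|^2\le C\int_{B^jE}Q(\xi,\xi)\,d\xi\longrightarrow0\qquad(j\to\infty).$$
Such functions $u$ are dense, so $\bigcap_jD^jV=\{0\}$. ∎

## 4. Proof of Theorem C, part 2

Again let $P=P_f$. Call a measurable field of orthogonal projections $Q(x)$ on $\ell^2(x)$ *admissible* if
$$P\le Q\le\alpha Q,\qquad\tau(Q)<\infty,\qquad\delta_Q:=\operatorname{rank}(\alpha Q-Q)\le L.$$
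By (3) and (5), the range projection of $P$ is admissible. Every admissible $Q$ satisfies
$$\delta_Q=R(\operatorname{rank}Q)-\operatorname{rank}Q,\qquad0<(N-1)\tau(Q)=\int\delta_Q\le L.$$

It follows that an increasing sequence of admissible fields is eventually constant in almost every fiber, and that its limit is admissible. Choose such a sequence with $\tau(Q_{n+1})$ within $1/n$ of the supremum of $\tau$ over the admissible fields above $Q_n$. Its limit $Q$ is a maximal admissible field.

We claim that $\delta_Q=L$ almost everywhere. Suppose the set $\{x:\delta_Q(x)\ge1,\ \delta_Q(rx)<L\}$ has positive measure. Take a subset $E$ of positive measure inside one branch. Let $e(x)\le\alpha Q(x)-Q(x)$ be a projection of rank one for $x\in E$, and let $e=0$ elsewhere. Then $Q'=Q+e$ satisfies
$$Q'\le\alpha Q\le\alpha Q',\qquad\delta_{Q'}=\delta_Q+1_{rE}-1_E\le L.$$
This contradicts maximality. Hence, modulo null sets,
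$$\{\delta_Q\ge1\}\subset r^{-1}\{\delta_Q=L\}\subset r^{-1}\{\delta_Q\ge1\}.$$
The first set has positive measure, so by ergodicity all three have full measure. This proves the claim.

Choose isometries $G(x):\mathbb C^L\to\ell^2(x)$ with $GG^*=\alpha Q-Q$. After multiplying $G$ on the right by a unitary matrix, we may assume that $C=G^*F$ is positive semidefinite. Let $g(\xi)$ be the rows of $G$. Since $P\le Q\le I$, the pair $(Q,g)$ satisfies (3). So $g\in\mathcal P$ by Lemma 1. As $\|g\|^2=L$, we have $g\in\mathcal W$.

We have $0\le C\le I$, and therefore
$$I-C\le I-C^2=G^*(GG^*-FF^*)G=G^*\big(\alpha(Q-P)-(Q-P)\big)G\le G^*\alpha(Q-P)G .$$
Put $\varepsilon=L-\|f\|^2=(N-1)\tau(Q-P)$. Then $\int\operatorname{tr}(I-C)\le N\varepsilon/(N-1)$, and
$$\|f-g\|^2=2\int\operatorname{tr}(I-C)-\varepsilon\le\frac{N+1}{N-1}\,\varepsilon.\qquad∎$$

**Remark 2.** For $f=(1_\Delta,0,\dots,0)$ the kernel $P_f$ is diagonal, and the argument can be run with diagonal $Q$ and $e$ only. Then $\alpha Q-Q$ is the indicator of a set that meets each coset in $L$ points. Splitting this set into fundamental domains $W_1,\dots,W_L$ for $\mathbb Z^d$ gives
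$$w=(1_{W_1},\dots,1_{W_L})\in\mathcal W .$$
This recovers the known existence of wavelet sets [DLS, BMM].

## 5. Gluing wavelets

A *filter bank* consists of the following measurable data:

- finite-dimensional Hilbert spaces $K_x$, $x\in\mathbb T$, with $\int\dim K_x\,dx<\infty$;
- isometries $U_x:\bigoplus_{ry=x}K_y\to K_x\oplus\mathbb C^L$;
- vectors $\varphi(\xi)\in K_{[\xi]}$ and $f(\xi)\in\mathbb C^L$, $\xi\in\mathbb R^d$, such that
$$U_{[\xi]}\,\varphi(B^{-1}\xi)=(\varphi(\xi),f(\xi)),\qquad\lim_{n\to\infty}|\varphi(B^{-n}\xi)|=1.\tag{6}$$

In (6), $\varphi(B^{-1}\xi)$ is placed in the summand $y=[B^{-1}\xi]$. We call $f$ the *output*. Note that $R(\dim K)\le\dim K+L$, and that $|\varphi(B^{-n}\xi)|$ is nondecreasing in $n$.

**Lemma 3.** *The outputs of filter banks are exactly the elements of $\mathcal P$. In every filter bank,*
$$\sum_{\xi\in x}|\varphi(\xi)|^2\le\dim K_x.\tag{7}$$

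*Proof.* Given a filter bank, put $P(\xi,\eta)=\langle\varphi(\xi),\varphi(\eta)\rangle$. Since $U_x$ is an isometry, (6) implies (3). By Lemma 1, $P(x)\le I$. Also $\operatorname{rank}P(x)\le\dim K_x$. This gives (7) and $\tau(P)<\infty$, so $f\in\mathcal P$.

Conversely, given $f\in\mathcal P$, put
$$\varphi(\xi)=(f(B^j\xi))_{j\ge1}\in\ell^2(\mathbb N;\mathbb C^L),\qquad K_x=\operatorname{span}\{\varphi(\xi):\xi\in x\}.$$
Then $\dim K_x=\operatorname{rank}P_f(x)$, which is integrable by (5). The vectors $\varphi(B^{-1}\xi)$, $\xi\in x$, span the external direct sum $\bigoplus_{ry=x}K_y$. By (3) they have the same Gram matrix there as the vectors $(\varphi(\xi),f(\xi))$. So the first equation in (6) defines an isometry $U_x$. The limit in (6) follows from (1). ∎

When filter banks are pasted together, the inequality $R(\dim K)\le\dim K+L$ can fail along the seams. The next lemma repairs it.

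**Lemma 4.** *Let $0\le\chi\le\mu$ be integrable integer-valued functions on $\mathbb T$ with $R\chi\le L$. Put $e=(R\mu-\mu-L)_+$. There is an integer-valued function $\nu$ with*
$$\chi\le\nu\le\mu,\qquad R\nu\le\nu+L,\qquad R(\mu-\nu)\le e+(\mu-\nu).\tag{8}$$
*In particular $\int(\mu-\nu)\le\int e$.*

*Proof.* Put $\mu_0=\mu$. To obtain $\mu_{n+1}$, lower the values of $\mu_n$ on each fiber $r^{-1}x$, taking the branches in order and staying at or above $\chi$, until
$$R\mu_{n+1}(x)=\min\big(R\mu_n(x),\ \mu_n(x)+L\big).$$
This is possible because the right side is at least $R\chi(x)$. The functions $\mu_n$ decrease, so by induction $R\mu_{n+1}=\min(R\mu,\mu_n+L)$. Their limit $\nu$ satisfies $R\nu=\min(R\mu,\nu+L)$. Hence
$$R(\mu-\nu)=(R\mu-\nu-L)_+\le e+(\mu-\nu).$$
Integration gives $(N-1)\int(\mu-\nu)\le\int e$. ∎

Call a sequence of measurable maps $c_n:\mathbb T\to\{1,\dots,k\}$ *almost invariant* if $|\{c_n\ne c_n\circ r\}|\to0$.

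**Proposition 5 (gluing).** *Let $X$ be $\mathcal P$ or $\mathcal W$, let $f_1,\dots,f_k\in X$, and let $(c_n)$ be almost invariant. Put*
$$h_n(\xi)=f_{c_n[\xi]}(\xi).$$
*Then there are $g_n\in X$ with $\|g_n-h_n\|\to0$.*

*Proof.* Fix filter banks $(K^i,U^i,\varphi_i)$ with outputs $f_i$. Put $m_i=\dim K^i$, $m=\sum_im_i$ and $H=\sum_i|f_i|$. For $p\ge0$ define
$$S_p=\{\xi\in\Omega_p:\ |\varphi_i(\xi)|\ge\tfrac12\text{ for all }i\},\qquad\Sigma_p=\{[\xi]:\xi\in S_p\}.$$
Then $B^{-1}S_p\subset S_p$, and
$$j_p(\xi)=\min\{j\ge0:\ B^{-j}\xi\in S_p\}$$
is finite. Since $B\Omega$ embeds in $\mathbb T$, we have $R1_{\Sigma_p}\le1$.

Fix $p$ and $n$ for now, and write $S,\Sigma,c,h$ for $S_p,\Sigma_p,c_n,h_n$. Put
$$J=r(\{c\ne c\circ r\}),\qquad Z=\Sigma\cup J .$$
Then $|J|\le N|\{c\ne c\circ r\}|$. If $x\notin J$, then $c(y)=c(x)$ for all $y\in r^{-1}x$.

**Step 1: the dimensions.** Define $\mu=1_\Sigma$ on $Z$ and $\mu(x)=m_{c(x)}(x)$ off $Z$. Since every $m_i\ge1$ on $\Sigma$, we have $\mu(x)\le m_{c(x)}(x)$ everywhere. If $x\notin Z$ and $i=c(x)$, then
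$$R\mu(x)\le Rm_i(x)\le m_i(x)+L=\mu(x)+L.$$
So the function $e$ of Lemma 4 satisfies $e\le1_Z\,Rm$. Apply that lemma with $\chi=1_\Sigma$, and put $Y=Z\cup\{\nu<\mu\}$. Then $\nu=1_\Sigma$ on $Z$, and
$$|Y|\le\int_Z(1+Rm).\tag{9}$$
If $x\notin Y$, the last inequality in (8) shows that $\nu=\mu$ on $r^{-1}x$. Thus
$$x\notin Y,\ \ ry=x\quad\Longrightarrow\quad c(y)=c(x),\ \text{ and either }y\in Z\text{ or }y\notin Y.\tag{10}$$

**Step 2: a new filter bank.** For $\xi\in S$ put
$$\varphi(\xi)=\varphi_{c[\xi]}(\xi)/|\varphi_{c[\xi]}(\xi)|.$$
Define spaces of dimension $\nu(x)$ by
$$K_x=\begin{cases}K_x^{c(x)}&x\notin Y,\\ \mathbb C\,\varphi(\xi)&x=[\xi],\ \xi\in S,\\ 0&x\in Z\setminus\Sigma,\\ \mathbb C^{\nu(x)}&x\in Y\setminus Z.\end{cases}$$

If $x\notin Y$, then by (10) each $K_y$ with $ry=x$ is a subspace of $K^{c(x)}_y$. In this case let $U_x$ be the restriction of $U^{c(x)}_x$.

If $x\in Y$, choose any isometry $U_x:\bigoplus_{ry=x}K_y\to K_x\oplus\mathbb C^L$, subject to one condition: if $x=[\xi]$ with $\xi\in S$, it must send the unit vector $\varphi(B^{-1}\xi)$ to $(\varphi(\xi),0)$. Such a choice exists because $R\nu\le\nu+L$.

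The recursion $U_{[\xi]}\varphi(B^{-1}\xi)=(\varphi(\xi),g(\xi))$ holds on $S$ with $g=0$. It defines $\varphi$ and $g$ everywhere else, by induction on $j_p(\xi)$. We obtain a filter bank, so $g\in\mathcal P$.

**Step 3: the output.** Suppose $[\xi]\notin Y$, and put $i=c[\xi]$. Let $j\ge1$ be the least integer with $[B^{-j}\xi]\in Z$, and put $\eta=B^{-j}\xi$. By (10), the points $[B^{-l}\xi]$ lie outside $Y$ for $0\le l<j$, and $c[B^{-l}\xi]=i$ for $0\le l\le j$. So the new bank agrees with the $i$-th bank along the path from $\eta$ to $\xi$. Hence there is a linear map $\Lambda:K^i_{[\eta]}\to\mathbb C^L$ such that
$$g(\xi)=\Lambda\varphi(\eta),\qquad h(\xi)=f_i(\xi)=\Lambda\varphi_i(\eta).$$

If $\eta\in S$, this gives $g(\xi)=h(\xi)/|\varphi_i(\eta)|$.

If $\eta\notin S$, then $\varphi(\eta)=0$, and so $g(\xi)=0$. Indeed, either $K_{[\eta]}=0$, or $[\eta]=[\eta']$ for some $\eta'\in S$. In the second case $\dim K_{[\eta]}=1=|\varphi(\eta')|^2$, and (7) forces $\varphi(\eta)=0$.

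In all cases,
$$|g(\xi)-h(\xi)|\le H(\xi)\qquad([\xi]\notin Y).\tag{11}$$

**Step 4: the error.** Call $\xi$ *$p$-regular* if $[B^{-l}\xi]\notin\Sigma_p$ for $0\le l<j_p(\xi)$. For such $\xi$ put
$$\varepsilon_p(\xi)=\max_i\big(|\varphi_i(B^{-j_p(\xi)}\xi)|^{-1}-1\big),$$
and put $\varepsilon_p(\xi)=1$ otherwise. Then $0\le\varepsilon_p\le1$.

We check that $\varepsilon_p(\xi)\to0$ as $p\to\infty$. Choose $l_0$ with $B^{-l_0}\xi\in\Omega$. For $l\ge l_0$ we have $[B^{-l}\xi]\in\Sigma_p$ only if $B^{-l}\xi\in S_p$. The finitely many points $[B^{-l}\xi]$ with $0\le l<l_0$ are nonzero, so they lie outside $\Sigma_p$ for large $p$. Thus $\xi$ is $p$-regular for large $p$. Also $j_p(\xi)\to\infty$, so the claim follows from (6).

Let $E$ be the set of $\xi$ such that $[B^{-l}\xi]\in J$ for some $0\le l<j_p(\xi)$. If $\xi$ is $p$-regular, $\xi\notin E$ and $[\xi]\notin Y$, then the integer $j$ of Step 3 equals $j_p(\xi)$. In that case $|g(\xi)-h(\xi)|\le\varepsilon_p(\xi)H(\xi)$. Using (4) over $Y$ and (11) at the remaining points, we get
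$$\|g-h\|^2\le4L|Y|+\int\varepsilon_p^2H^2+\int_EH^2.\tag{12}$$

Keep $p$ fixed and let $n\to\infty$, so that $|J|\to0$. Then $\int_EH^2\to0$. To see this, note that $\int_{\{j_p>M\}}H^2$ is small for large $M$. For each $l<M$, the image of $H^2d\xi$ under $\xi\mapsto[B^{-l}\xi]$ is a finite absolutely continuous measure, so the mass it gives to $J$ tends to $0$.

By (9) and (12),
$$\limsup_n\operatorname{dist}(h_n,\mathcal P)^2\le4L\int_{\Sigma_p}(1+Rm)+\int\varepsilon_p^2H^2.$$
The right side tends to $0$ as $p\to\infty$, because $m$ and $H^2$ are integrable. This proves the proposition for $X=\mathcal P$.

If $X=\mathcal W$, then $\|h_n\|^2=L$ by (4). The Parseval approximants therefore satisfy $\|g_n\|^2\to L$. By Theorem C, part 2, their distance from $\mathcal W$ tends to $0$. ∎

## 6. Proof of Theorem A

Throughout this section $X$ is $\mathcal W$ or $\mathcal P$. It is nonempty by Remark 2.

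### 6.1. A complete metric

We first record an averaging property. If $(c_n)$ is almost invariant and $u_1,\dots,u_k\in L^1(\mathbb R^d)$, then
$$\int u_{c_n[\xi]}(\xi)\,d\xi-\sum_i|\{c_n=i\}|\int u_i\longrightarrow0.\tag{13}$$
Indeed, every weak limit point of $1_{\{c_n=i\}}$ in $L^2(\mathbb T)$ is $r$-invariant, hence constant. So $1_{\{c_n=i\}}-|\{c_n=i\}|$ tends to $0$ weak-$*$ in $L^\infty(\mathbb T)$. Testing against the periodization of $u_i$ gives (13).

Define a weight by $\omega=N^{-j}$ on $B^j\Delta$. Let $\mathcal H=L^2(\mathbb R^d,(1+\omega)d\xi;\mathbb C^L)$, with norm $\|\cdot\|_*$. We have
$$\int|f|^2\omega=\int_\Delta\sum_{j\in\mathbb Z}|f(B^j\xi)|^2\,d\xi ,$$
and this equals $|\Delta|$ for $f\in\mathcal P$. Hence $|\Delta|\le\|f\|_*^2\le L+|\Delta|$ on $\mathcal P$.

**Lemma 6.** *The set $X$ is closed in $\mathcal H$, and the norms $\|\cdot\|$ and $\|\cdot\|_*$ induce the same topology on it. In Proposition 5 we also have $\|g_n-h_n\|_*\to0$.*

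*Proof.* By the Cauchy–Schwarz inequality, the left side of (1) is a continuous map $\mathcal H\to L^1(\Delta)$. Likewise the left side of (2) is a continuous map $L^2\to L^1(\mathbb R^d)$. So $\mathcal P$ and $\mathcal W$ are closed in $\mathcal H$.

Let $h_n$ and $H$ be as in Proposition 5, and let $g_n\in\mathcal P$ be any sequence with $\|g_n-h_n\|\to0$. The weight $\omega$ is bounded off $\Omega_p$, so $\int_{\Omega_p^c}|g_n-h_n|^2\omega\to0$. By (13),
$$\int|h_n|^2\omega\to|\Delta|=\int|g_n|^2\omega.$$
Subtracting the integrals over $\Omega_p^c$ gives $\int_{\Omega_p}|g_n|^2\omega=\int_{\Omega_p}|h_n|^2\omega+o(1)$. Therefore
$$\limsup_n\int|g_n-h_n|^2\omega\le4\int_{\Omega_p}H^2\omega,$$
and the right side tends to $0$ as $p\to\infty$. The case $k=1$ shows that the two topologies agree on $X$. ∎

### 6.2. A continuous family of almost invariant functions

**Lemma 7.** *There are measurable functions $\theta_s:\mathbb T\to(0,1)$, $0<s<1$, with the following properties.*

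1. *The value $\theta_s(x)$ is continuous in $s$, and every level set of $\theta_s$ is null.*
2. *If $s_n\to1$ and $t_n\in[0,1]$, then the indicators of the sets $\{\theta_{s_n}<t_n\}$ form an almost invariant sequence.*

*Proof.* Let $a(x)\in\{0,\dots,N-1\}$ label the branch containing $x$. Since $|\{a=i\}\cap r^{-1}E|=|E|/N$ for every measurable $E$, the functions $a\circ r^k$, $k\ge0$, are independent and uniformly distributed. Let $b$ be $a$ normalized to have mean $0$ and variance $1$, and put
$$\zeta_s=\sqrt{1-s^2}\,\sum_{k\ge0}s^k\,b\circ r^k .$$
Then $\|\zeta_s-\zeta_s\circ r\|_2^2=2(1-s)$. By the Lindeberg central limit theorem, the law of $\zeta_s$ tends to the standard normal law as $s\to1$.

The law of $\zeta_s$ has no atoms. Indeed, choose $q$ with $s^q<1/N$. The subseries over the multiples of $q$ determines its digits, so it has no atoms, and it is independent of the rest of the series.

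Let $\theta_s$ be the standard normal distribution function evaluated at $\zeta_s$. Property 1 follows. As $s\to1$, the distribution function of $\theta_s$ converges uniformly to that of the uniform law, and $\|\theta_s-\theta_s\circ r\|_2\to0$. For any $\eta>0$, the symmetric difference of $\{\theta_s<t\}$ and its preimage under $r$ is contained in
$$\{|\theta_s-t|\le\eta\}\cup\{|\theta_s-\theta_s\circ r|>\eta\}.$$
Its measure is thus at most $2\eta+o(1)$, uniformly in $t$. This proves property 2. ∎

### 6.3. The retraction

**Proposition 8.** *There is a continuous retraction of $\mathcal H$ onto $X$.*

*Proof.* Let $\rho(u)$ be the distance from $u$ to $X$ in $\mathcal H$, and put $O=\mathcal H\setminus X$. The open sets $\{u\in O:\|u-f\|_*<2\rho(u)\}$, $f\in X$, cover the separable metric space $O$. So there are a locally finite partition of unity $(\lambda_i)_{i\ge1}$ on $O$ and points $f_i\in X$ such that
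$$\lambda_i(u)>0\quad\Longrightarrow\quad\|u-f_i\|_*<2\rho(u).\tag{14}$$

For $u\in O$ and $0<s<1$, let $c_{u,s}(x)$ be the index $i$ for which
$$\sum_{l<i}\lambda_l(u)\le\theta_s(x)<\sum_{l\le i}\lambda_l(u).$$
Put $h(u,s)(\xi)=f_{c_{u,s}[\xi]}(\xi)$. The map $h:O\times(0,1)\to\mathcal H$ is continuous, by local finiteness, Lemma 7(1) and dominated convergence.

Suppose that $u_n\to u\in O$ and $s_n\to1$. The maps $c_n=c_{u_n,s_n}$ take values in a fixed finite set, and they are almost invariant by Lemma 7(2). Proposition 5 and Lemma 6 give $\rho(h(u_n,s_n))\to0$. By (13) and (14),
$$\|h(u_n,s_n)-u\|_*^2=\sum_i|\{c_n=i\}|\,\|f_i-u\|_*^2+o(1)\le4\rho(u)^2+o(1).$$

Since $\rho(u)>0$, it follows that every point of $O$ has a neighborhood $U\subset O$ and a number $s_U\in(0,1)$ such that
$$\rho(h(u,s))\le\tfrac12\rho(u),\qquad\|h(u,s)-u\|_*\le3\rho(u)\tag{15}$$
for all $u\in U$ and $s\in[s_U,1)$.

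Average the numbers $s_U$ with a locally finite partition of unity subordinate to these neighborhoods. This gives a continuous function $s:O\to(0,1)$. For each $u$ we have $s(u)\ge s_U$ for some $U$ containing $u$, so (15) holds with $s=s(u)$.

Define $\Theta(u)=h(u,s(u))$ on $O$ and $\Theta(u)=u$ on $X$. The second inequality in (15) shows that $\Theta$ is continuous at the points of $X$, and hence on all of $\mathcal H$. Moreover,
$$\rho(\Theta^nu)\le2^{-n}\rho(u),\qquad\|\Theta^{n+1}u-\Theta^nu\|_*\le3\cdot2^{-n}\rho(u).$$
The iterates therefore converge locally uniformly to a continuous map $\Theta^\infty:\mathcal H\to X$ that fixes $X$ pointwise. ∎

This already solves the connectivity problem: $t\mapsto\Theta^\infty((1-t)f+tg)$ is a path in $X$ from $f$ to $g$. With $g$ fixed, the same formula contracts $X$ to a point.

### 6.4. The homeomorphism type

We use Toruńczyk's characterization of Hilbert space [T]. Let $\mathbb I$ denote the Hilbert cube.

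> A separable, completely metrizable absolute retract $X$ is homeomorphic to $\ell^2$ provided that the following holds. For all continuous maps $u:\mathbb N\times\mathbb I\to X$ and $\varepsilon:X\to(0,\infty)$, there is a continuous $v:\mathbb N\times\mathbb I\to X$ such that $\operatorname{dist}(u(z),v(z))<\varepsilon(u(z))$ for all $z$, and the sets $v(\{n\}\times\mathbb I)$ form a discrete family in $X$.

By Lemma 6 and Proposition 8, $(X,\|\cdot\|_*)$ is a separable complete absolute retract. Let $u$ and $\varepsilon$ be given. Put
$$M=(L+|\Delta|)^{1/2},\qquad a(f)=\min\big(1,\varepsilon(f)/(2M)\big).$$
The functions $b_k(\xi)=\operatorname{sign}\sin(2^k\pi\xi_1)$, $k\ge1$, are $\mathbb Z^d$-periodic and tend to $0$ weak-$*$ in $L^\infty$. Hence $\langle f,b_kg\rangle_*\to0$, uniformly for $f$ and $g$ in a compact subset of $\mathcal H$.

For $z\in\{n\}\times\mathbb I$, write $u=u(z)$ and $a=a(u(z))$, and define
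$$v(z)=e^{iab_{k_n}}u=(\cos a)\,u+i(\sin a)\,b_{k_n}u .$$
Multiplication by a periodic unimodular function preserves (1), (2) and the norm, so $v(z)\in X$. Also $\|v(z)-u\|_*\le Ma<\varepsilon(u)$.

We choose the integers $k_n$ inductively. The set $C_n=v(\{1,\dots,n-1\}\times\mathbb I)$ is compact, and $a$ has a positive minimum on the compact set $u(\{n\}\times\mathbb I)$. So for $k_n$ large enough,
$$|\langle v(z)-f,\ b_{k_n}u\rangle_*|\ge\tfrac12(\sin a)\|u\|_*^2\qquad(z\in\{n\}\times\mathbb I,\ f\in C_n).$$
It follows that
$$\operatorname{dist}_*(v(z),C_n)\ge\tfrac12|\Delta|^{1/2}\sin a(u(z))\qquad(z\in\{n\}\times\mathbb I).\tag{16}$$
In particular the compact sets $v(\{n\}\times\mathbb I)$ are pairwise disjoint.

Suppose they do not form a locally finite family. Then $v(z_j)\to f\in X$ for some $z_j\in\{n_j\}\times\mathbb I$ with $n_1<n_2<\cdots$. By (16), $a(u(z_j))\to0$. Hence $u(z_j)\to f$, and so $a(f)=0$, a contradiction.

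A locally finite family of disjoint closed sets is discrete. Toruńczyk's theorem applies, and Theorem A follows. ∎

## 7. Proof of Theorem B

We reduce the theorem to statements about finite matrices.

Take $w=(1_{W_1},\dots,1_{W_L})\in\mathcal W$ from Remark 2, and put $W=\bigcup_lW_l$. By (1), the sets $B^jW_l$ partition $\mathbb R^d$. Let $\pi_l(\xi)$ be the point of $W_l$ congruent to $\xi$ modulo $\mathbb Z^d$. Let $\kappa(\xi)$ be the point of $W$ in the $B$-orbit of $\xi$.

### 7.1. Finite blocks

Put $\Gamma=\bigcup_jB^j\mathbb Z^d$. The group $\Gamma\rtimes\mathbb Z$ generated by $B$ and the integer translations is countable and solvable, and it acts nonsingularly on $\mathbb R^d$. By the Connes–Feldman–Weiss theorem [CFW], its orbit relation is, off a null set, an increasing union of measurable equivalence relations $E_n$ with finite classes.

We may assume that the classes of $E_n$ have at most $n$ points. To arrange this, let $E_0$ be equality, and replace the $E_n$-class of each point by its largest $E_k$-class, $k\le n$, that has at most $n$ points. The new relations still increase and have the same union.

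Define
$$\xi\sim_n\eta\quad\Longleftrightarrow\quad\xi-\eta\in\Gamma\ \text{ and }\ \kappa(\xi)\mathrel{E_n}\kappa(\eta).$$
These equivalence relations are $B$-invariant, and they increase to congruence modulo $\Gamma$. Only countably many $\xi$ satisfy $B^j\xi-\xi\in\Gamma$ for some $j\ne0$. So $\kappa$ is injective on almost every coset of $\Gamma$, and the $\sim_n$-class $C_n(\xi)$ has at most $n$ points.

Translations preserve Lebesgue measure, so
$$\|u\|^2=\int\frac1{\#C_n(\xi)}\sum_{\eta\in C_n(\xi)}|u(\eta)|^2\,d\xi .$$
Hence a uniformly bounded measurable family of matrices, one acting on each class, defines a bounded operator on $L^2(\mathbb R^d)$.

Let $\mathcal E_n$ be the vector space of bounded $f\in L^2(\mathbb R^d;\mathbb C^L)$ such that $f_l(\xi)=0$ unless $\xi\sim_n\pi_l(\xi)$. These spaces increase and contain $w$. Their union is dense, because $\xi\sim_n\pi_l(\xi)$ for all large $n$. For $f\in\mathcal E_n$ define
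$$S_fu(\xi)=\sum_{j,l}f_l(B^{-j}\xi)\,u\big(B^j\pi_l(B^{-j}\xi)\big).$$
The points at which $u$ is evaluated lie in the disjoint sets $B^jW_l$. Those with a nonzero coefficient belong to $C_n(\xi)$. So $S_f$ acts on $C_n(\xi)$ by a matrix $S_f(\xi)$ of size at most $n$, with entries bounded by $\|f\|_\infty$. In particular $S_f$ is bounded. It depends linearly on $f$, and $S_w=I$.

Direct substitution shows that $S_f$ maps
$$N^{-j/2}e^{-2\pi ik\cdot B^{-j}\xi}\,1_{W_l}(B^{-j}\xi)\quad\text{to}\quad N^{-j/2}e^{-2\pi ik\cdot B^{-j}\xi}\,f_l(B^{-j}\xi).$$
That is, on the Fourier side it maps the orthonormal basis generated by $w$ to the system generated by $f$. Put
$$\mathcal G_n=\{f\in\mathcal E_n:\ \operatorname*{ess\,inf}_\xi|\det S_f(\xi)|>0\}.$$
For $f\in\mathcal G_n$ the operator $S_f$ is invertible, by Cramer's rule. So $\mathcal G_n\subset\mathcal R$. Also $\mathcal G_n\subset\mathcal G_{n+1}$, because each $\sim_{n+1}$-class is a union of at most $n+1$ classes of $\sim_n$. Put $\mathcal G=\bigcup_n\mathcal G_n$.

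Call a measurable scalar function *invariant* if it is constant on $\sim_n$-classes and on $B$-orbits. The function $\det S_f(\xi)$ is invariant, since $S_f(B\xi)$ is the matrix $S_f(\xi)$ with relabeled indices. If $z$ is bounded and invariant, then $zf\in\mathcal E_n$ and $S_{zf}(\xi)=z(\xi)S_f(\xi)$.

### 7.2. Density

Let $f\in\mathcal E_n$ and $0<\varepsilon<1$. The polynomial $z\mapsto\det(S_f(\xi)+zI)$ is monic, of degree at most $n$. So one of the $n+1$ points $k\varepsilon/n$, $0\le k\le n$, is at distance at least $\varepsilon/(2n)$ from all its roots. Let $z(\xi)$ be the first such point.

Then $z$ is invariant, and
$$|\det S_{f+zw}(\xi)|\ge\big(\varepsilon/(2n)\big)^n,\qquad\|zw\|\le\varepsilon\sqrt L .$$
So $f+zw\in\mathcal G_n$. Hence $\mathcal G$ is dense in $L^2$, and so is $\mathcal R$.

### 7.3. Paths

We claim that any $f,g\in\mathcal G_n$ are joined by a path in $\mathcal G_n$ that stays within distance $\|f-g\|$ of $f$. Consider the polynomials
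$$p_\xi(z)=\det\big((1-z)S_f(\xi)+zS_g(\xi)\big).$$
They have degree at most $n$ and uniformly bounded coefficients, and $|p_\xi(0)|$ and $|p_\xi(1)|$ are bounded below. So they lie in a compact set $\mathcal K$ of polynomials of degree at most $n$ that vanish at neither $0$ nor $1$.

The $n+1$ arcs
$$\gamma_k(t)=t+i\tfrac kn\,t(1-t)\qquad(0\le t\le1,\ \ 0\le k\le n)$$
lie in the closed unit disc and meet only at their endpoints. Every $p\in\mathcal K$ is therefore zero-free on at least one of them. The continuous function $p\mapsto\max_k\min_t|p(\gamma_k(t))|$ is thus positive on $\mathcal K$, and so it has a positive lower bound there.

Let $k(\xi)$ be the least index attaining this maximum for $p_\xi$. It is an invariant function. Hence
$$t\longmapsto f+\gamma_{k(\cdot)}(t)\,(g-f)$$
is an $L^2$-continuous path in $\mathcal G_n$ with the claimed property.

Now let $f\in\mathcal R$. Choose $f_j\in\mathcal G$ with $f_1=w$ and $f_j\to f$. Join $f_j$ to $f_{j+1}$ as above, during the time interval $[1-1/j,\ 1-1/(j+1)]$. The diameters of these paths tend to $0$, so their concatenation extends continuously to $t=1$ with value $f$. This is a path in $\mathcal R$ from $w$ to $f$, and Theorem B follows. ∎
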